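\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\PC}{\mathbb{P}\mathbb{C}}
\newcommand{\G}{\Gamma}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bim}{\mathfrak{M}}
\newcommand{\nuke}{\mathcal{N}}
\newcommand{\img}[1]{\mathop{\mathrm{IMG}}(#1)}
\newcommand{\arr}{\rightarrow}
\newcommand{\alb}{\mathsf{X}}
\newcommand{\xmo}{\alb^{-\omega}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\lims}{\mathcal{J}_{\G}}
\newcommand{\si}{\mathsf{s}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]

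\title[Sub-hyperbolicity of post-critically finite endomorphisms]
{Sub-hyperbolicity and Julia sets of post-critically finite
endomorphisms of $\PC^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every post-critically finite endomorphism of $\PC^k$
is sub-hyperbolic on the support of its measure of maximal entropy,
and that this set is the limit space of the iterated monodromy
group. In particular, it has a polyhedral model.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

V.~Nekrashevych constructed in~\cite{nek:julia} a sequence of
three-dimensional polyhedra associated with the endomorphism
\[f_0([z:w:u])=[(w-2z)^2:(w-2u)^2:w^2]\]
of $\PC^2$, which goes back to J.~E. Forn{\ae}ss and
N.~Sibony~\cite{fs}. The inverse limit of these polyhedra is the
limit space of the iterated monodromy group of $f_0$. Its
identification with the Julia set in~\cite[Theorem~5.7]{nek:julia}
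depends on the conjecture that $f_0$ is sub-hyperbolic, i.e., expands
an orbispace metric near the Julia set. Section~2 of the same paper
asks for a general theorem of this kind for post-critically finite
endomorphisms of projective spaces.

We prove such a theorem here, in every dimension and with no
assumptions on the post-critical set (Theorem~\ref{th:main}). Let $f$
be post-critically finite and let $J$ be the support of its measure
of maximal entropy. We show that the complement of $J$ is the basin
of an algebraic attractor $E$, that the complement of $E$ carries an
orbispace metric which is uniformly expanded near $J$, and that
$\img{f}$ is a contracting group with limit space $J$. So $J$ is
always connected, locally connected, and an inverse limit of
polyhedra. The proofs work for polarized endomorphisms of normal
projective varieties, which allows us to apply them again inside the
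attractor.

In dimension one these statements are well known,
see~\cite[Chapter~6]{nek:book}. In higher dimensions iterated
monodromy groups have been studied in particular examples,
see~\cite{belkkoch,nek:julia,nek:mating}. The limit space is
identified with $J$ for another skew product of $\PC^2$
in~\cite[Proposition~3.1]{nek:mating}. We quote~\cite{nek:julia} in
its 2008 version, and claim novelty for the general theorem rather
than for the single map $f_0$.

The closest analytic results are the following.
T.~Ueda~\cite{ueda:orbits} proved normality of the inverse branches
and introduced points of bounded ramification. For strictly critically
finite maps he showed that $J=\PC^k$, see~\cite{ueda:crfin}, and
also~\cite{jonsson} for $k=2$. Z.~Ji~\cite{ji} proved for $k=2$ that a
compact invariant set without critical points is expanding, and
described the complement of $J$ up to the stable manifolds of
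hypothetical ``sporadic'' cycles. Recently R.~Sun and
S.~Zhao~\cite{sunzhao} attached to each periodic point an attracting
subvariety, and deduced that the Fatou set consists of
superattracting basins in all dimensions,
extending~\cite{rong,astorg}. An appendix by Ji applies their results
to Julia sets in $\PC^2$, so we do not claim part~(1) of
Theorem~\ref{th:main} as new for the plane. V.~T. Le~\cite{le} proved
that every multiplier of a periodic point is zero or has modulus
greater than one. These results do not give uniform expansion on $J$
when $J$ contains critical points, which is what the combinatorial
models require.

We borrow from Ueda the normality lemma and the use of local branched
coverings on which all inverse branches are single-valued. Fixed sets
of limits of inverse branches were used in~\cite{ueda:orbits,le}.
Lemma~\ref{l:local} is related to the study of formal germs at
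periodic points in~\cite{sunzhao}. The results of~\cite{sunzhao,le}
are not used in the proof of Theorem~\ref{th:main}.

\subsection{Overview of the paper}

Section~\ref{s:maps} describes the class of maps and states the main
theorem. Section~\ref{s:techniques} collects the tools from the theory
of self-similar groups and from complex geometry.

The attractor $E$ is studied in Section~\ref{s:attractor}. It is the
set of points with infinite local monodromy group. The main step is an
estimate showing that orbits approach the post-critical set for as
long as they stay near $E$.

In Section~\ref{s:metric} we represent the complement of $E$ as the
quotient of a complex space $\X$ by $\img{f}$. The inverse branches of
$f$ become self-maps of $\X$. If their long compositions did not
shrink compact sets, then some limit of them would fix a closed
analytic set of positive dimension. We show that the Green function,
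which is bounded, would be unbounded on this set. This leads to the
expanding metric.

The combinatorial models are obtained in Section~\ref{s:model}. In the
last section we combine our theorem with one of Sun and Zhao to
describe the asymptotic behavior of all orbits in $\PC^k$.

\section{The endomorphisms}
\label{s:maps}

Let $V$ be an irreducible normal complex projective variety of
dimension $k\ge 1$. A morphism $f:V\arr V$ is \emph{polarized} if
$f^*L\cong L^{\otimes d}$ for an ample line bundle $L$ and some
$d\ge 2$. Every endomorphism of $\PC^k$ of degree $d\ge 2$ is
polarized. A polarized endomorphism is finite, surjective, and open,
and has topological degree $d^k$.

The \emph{local degree} $\deg_xf$ is the number of preimages near $x$
of a generic point near $f(x)$. It is multiplicative under
composition. The \emph{critical set} $C=\{x:\deg_xf>1\}$ is algebraic,
and $f$ is locally biholomorphic outside of it.

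\begin{defi}
A polarized endomorphism $f$ is \emph{post-critically finite} if there
is an algebraic subset $D\ne V$ that contains $f(C)$ and the singular
points of $V$, and satisfies $f(D)\subset D$.
\end{defi}

For $V=\PC^k$ this is the usual notion. The general setting is the one
of~\cite{sunzhao,le}. We fix $f$ and $D$, and write
$V^\circ=V\setminus D$. Then $f^{-n}(V^\circ)\subset V^\circ$, and
$f^n$ is an unramified covering over $V^\circ$.

Using a high power of $L$, embed $V$ into some $\PC^N$ so that $f$ is
induced by a homogeneous polynomial map $F$ of degree $d$ with no
zeros on the punctured cone over $V$. We denote by $\dist$ the
Fubini--Study distance, so that
$\cos\dist([v],[w])=|\langle v,w\rangle|/(\|v\|\|w\|)$. The Green
function $G=\lim d^{-n}\log\|F^n\|$ on the punctured cone satisfies
\[G\circ F=d\cdot G,\qquad G(v)=\log\|v\|+g([v]),\]
where $g$ is a continuous function on $V$.

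The \emph{equilibrium measure} $\mu$ is the normalized measure
$(\omega_{FS}+dd^cg)^k$, computed on a resolution if $V$ is singular.
It is invariant, gives no mass to proper algebraic subsets, and
satisfies $f^*\mu=d^k\mu$. For $\PC^k$ it is the measure of maximal
entropy, see~\cite{ds}. We call its support $J$ the \emph{Julia set}.
We have $f^{-1}(J)=J$.

A compact set $A=f(A)$ is \emph{attracting} if $\dist(f^n(z),A)\to 0$
uniformly on a neighborhood of $A$. Its \emph{basin} is the open set
of points whose orbits converge to $A$. We allow $A=\emptyset$. Denote
\[E=\bigl\{y\in V\;:\;\sup\{\deg_xf^n:n\ge 1,\ f^n(x)=y\}=\infty\bigr\}.\]

\begin{theorem}
\label{th:main} Let $f$ be a post-critically finite endomorphism of
$\PC^k$ or, more generally, of a normal projective variety $V$.
\begin{enumerate}
\item The set $E$ is algebraic and attracting, and its basin is
$V\setminus J$.
\item The map $f$ is sub-hyperbolic: there is a complete orbispace
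length metric on $V\setminus E$ that is uniformly expanded by $f$ on
a neighborhood of $J$.
\item The group $\img{f}$ is contracting, and its limit dynamical
system is topologically conjugate to $f:J\arr J$.
\end{enumerate}
\end{theorem}

Part~(1) is contained in Propositions~\ref{pr:E}, \ref{pr:attracting},
and~\ref{pr:KJ}. The precise form of part~(2) is
Theorem~\ref{th:metric}, and part~(3) is Theorem~\ref{th:limit}.

If $V=\PC^k$ and $E$ is finite, then $J$ is the complement of the
Fatou set, by part~(1). In general one can not replace $J$ by the
complement of the Fatou set: for $[z^2:w^2:u^2]$ the latter contains
the critical fixed point $[1:1:0]$.

We will use the following lemma of Ueda~\cite[Theorem~2.1]{ueda:orbits},
whose proof carries over to our setting.

\begin{lemma}
\label{l:ueda} Let $Z$ be a connected normal complex space and let
$\psi:Z\arr V$ be holomorphic. The holomorphic maps $\phi:Z\arr V$
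such that $f^n\circ\phi=\psi$ for some $n\ge 0$ form a normal family.
A limit of such maps with $n\to\infty$ has, near every point, a
holomorphic lift $\Phi$ to the punctured cone such that
$G\circ\Phi=0$.
\end{lemma}

\begin{proof}
Let $\Omega\subset Z$ be a simply connected open set on which $\psi$
has a lift $\Psi$. The pairs $(\zeta,v)$ with $[v]=\phi(\zeta)$ and
$F^n(v)=\Psi(\zeta)$ form an unramified covering of $\Omega$. Hence
$\phi$ has a lift $\Phi$ with $F^n\circ\Phi=\Psi$, and then
$G\circ\Phi=d^{-n}G\circ\Psi$. Since $g$ is bounded, the functions
$\log\|\Phi\|$ are locally uniformly bounded. Both statements follow
from Montel's theorem.
\end{proof}

\section{Techniques}
\label{s:techniques}

\subsection{Iterated monodromy groups}
\label{ss:img}

See~\cite{nek:book} for details on this subsection. Fix $t\in V^\circ$.
The group $\G=\img{f}$ is the quotient of $\pi_1(V^\circ,t)$ by the
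subgroup of loops all of whose lifts by all iterates of $f$ are loops.
It acts faithfully on the tree $\bigsqcup_nf^{-n}(t)$.

Put $\alb=f^{-1}(t)$ and choose for each $x\in\alb$ a path $\ell_x$ in
$V^\circ$ from $t$ to $x$. For a loop $\gamma$, let $\gamma_x$ be its
$f$-lift starting at $x$, let $\gamma(x)$ be the end of $\gamma_x$,
and put $\gamma|_x=\ell_{\gamma(x)}^{-1}\gamma_x\ell_x$. Paths are
composed from right to left. These operations are well defined on
$\G$, and are extended to words by
$\gamma(xv)=\gamma(x)\gamma|_x(v)$ and $\gamma|_{xv}=\gamma|_x|_v$.
The associated bimodule is $\bim=\alb\times\G$, with the left action
given by $\gamma\cdot x=\gamma(x)\cdot\gamma|_x$.

The group $\G$ is finitely generated, since $V^\circ$ is
quasi-projective. The set $f^{-1}(V^\circ)$ is the complement of a
proper analytic subset of the connected manifold $V^\circ$. So it is
connected, and its fundamental group maps onto that of $V^\circ$. This
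means that $\G$ is \emph{self-replicating}.

The group $\G$ is \emph{contracting} if there is a finite set
$\nuke\subset\G$ such that, for each $\gamma\in\G$, we have
$\gamma|_v\in\nuke$ for all long enough words $v$. The smallest such
set is the \emph{nucleus}. Sequences $\ldots x_2x_1$ and
$\ldots y_2y_1$ in $\xmo$ are \emph{asymptotically equivalent} if
$\gamma_n(y_n\ldots y_1)=x_n\ldots x_1$ for all $n$, where the
elements $\gamma_n$ belong to a finite subset of $\G$. The quotient of
$\xmo$ by this relation is the \emph{limit space} $\lims$. Erasing the
last letter induces the \emph{limit dynamical system}
$\si:\lims\arr\lims$.

The next theorem is due to Nekrashevych. See
\cite[Sections~3.5--3.6]{nek:book} for the first statement. For the
rest see~\cite{nek:models}, as summarized in
\cite[Corollary~3.5 and Subsection~3.5]{nek:julia}.

\begin{theorem}
\label{th:models} Let $\G$ be finitely generated, self-replicating,
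and contracting. Then $\lims$ is connected and locally connected. If
$\Xi$ is the Cayley--Rips complex of $\G$ with respect to the nucleus,
then for some $m\ge 1$ there is a contracting equivariant map
$I:\Xi\otimes\bim^{\otimes m}\arr\Xi$. The space $\lims$ is the
inverse limit of the finite complexes
$\M_n=\Xi\otimes\bim^{\otimes mn}/\G$ with respect to the maps induced
by $I$, and $\si^m$ is the limit of the maps $p_n:\M_{n+1}\arr\M_n$
erasing the last $m$ letters.
\end{theorem}

\subsection{Good neighborhoods}
\label{ss:good}

Removing a nowhere dense analytic subset does not disconnect a normal
complex space. We call a connected open neighborhood $W$ of $y\in V$
\emph{good} if $\pi_1(W\setminus D)$ is finitely generated and $y$ has
arbitrarily small connected open neighborhoods $W'$ for which
$\pi_1(W'\setminus D)\arr\pi_1(W\setminus D)$ is onto.

There is a Whitney stratification of $V$ into finitely many connected
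smooth locally closed algebraic strata such that $D$, and any other
prescribed algebraic subset, is a union of strata. By the Thom--Mather
theorem, a point of a stratum $S$ has arbitrarily small neighborhoods
$W$ that are homeomorphic, preserving the strata, to the product of a
ball $W\cap S$ with the open cone over a compact triangulable link,
see~\cite[Part~I, Chapter~1]{gm}. Such a set $W$ is a good
neighborhood of \emph{every} point of $W\cap S$.

\subsection{Orders of vanishing}

Let $\m_y$ be the maximal ideal of the ring of germs of holomorphic
functions on $V$ at $y$. Fix a resolution of singularities
$\sigma:\wh V\arr V$ that is an isomorphism over $V^\circ$. The next
lemma is a simple case of the uniform Chevalley lemma~\cite{abm}. It
is trivial, with $l=1$, when $V$ is smooth and $\sigma$ is the
identity.

\begin{lemma}
\label{l:chevalley} There is $l\ge 1$ such that, for all $a\in\wh V$
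and $\varphi\in\m_{\sigma(a)}\setminus\m_{\sigma(a)}^2$, the function
$\varphi\circ\sigma$ vanishes at $a$ to order at most $l$.
\end{lemma}

\begin{proof}
Let $A_l$ be the set of points $a$ at which the statement holds with a
given $l$. It is enough to test polynomials $\varphi$ of degree at
most $l$ in affine coordinates, so $A_l$ is constructible.

The completed local ring of $V$ at $\sigma(a)$ is a domain, since $V$
is normal. As $\sigma$ has generic rank $k$, this ring is mapped
injectively to the completed local ring at $a$. The preimages of the
powers of the maximal ideal at $a$ therefore have zero intersection.
By Chevalley's lemma, one of them is contained in the square of the
maximal ideal at $\sigma(a)$. So the increasing sets $A_l$ cover
$\wh V$. An irreducible complex variety is not a countable union of
proper subvarieties, hence $A_l=\wh V$ for some $l$, by Noetherian
induction.
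\end{proof}

\section{The attractor}
\label{s:attractor}

\subsection{Local monodromy}

Let $W$ be a good neighborhood of $y$. Denote by $\G_y$ the image of
$\pi_1(W\setminus D)$ in $\G$, defined up to conjugation, and by
$\nu(y)\le\infty$ its order. The number $\nu(y)$ is the minimum of the
orders of such images over all connected open neighborhoods of $y$. So
it does not depend on $W$, and $\nu\le\nu(y)$ on $W$.

\begin{lemma}
\label{l:components} Every connected component of $f^{-n}(W)$ contains
exactly one point $x\in f^{-n}(y)$, and is mapped onto $W$ with degree
$\deg_xf^n$. These degrees are the lengths of the orbits of $\G_y$ on
the $n$th level of the tree. We have $y\in E$ if and only if
$\nu(y)=\infty$.
\end{lemma}

\begin{proof}
By normality, the components of $f^{-n}(W)$ correspond to those of
$f^{-n}(W\setminus D)$, hence to the orbits of $\pi_1(W\setminus D)$
on a fiber. The orbits do not change when $W$ is replaced by a small
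$W'$ as in the definition of a good neighborhood. This proves the
first two statements.

In particular, all local degrees over $y$ are at most $\nu(y)$.
Conversely, if they are bounded, then the stabilizers in $\G_y$ of the
vertices of the tree have bounded index. Since $\G_y$ is finitely
generated, there are finitely many such subgroups. Their intersection
is trivial, so $\G_y$ is finite.
\end{proof}

\begin{proposition}
\label{pr:E} The set $E$ is an algebraic subset of $D$, and $f(E)=E$.
For every $x\in E$ we have $f^n(x)\in C$ for infinitely many $n$.
\end{proposition}

\begin{proof}
By Subsection~\ref{ss:good}, the function $\nu$ is constant on each
stratum. So $E$ is a closed union of strata, hence is algebraic, and
$\nu$ is bounded on $V\setminus E$ by a number $\nu_0$. It is clear
that $E\subset D$ and $f(E)\subset E$. If $y$ has no preimage in $E$,
then all local degrees over $y$ are at most $d^k\nu_0$. Hence
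$f(E)=E$, and $f$ permutes the irreducible components of $E$.

Let $Z$ be the union of one cycle of components, and let $Z'$ be the
union of the other components. It suffices to show that some component
of $Z$ lies in $C$. Suppose not. Then $A=Z\cap(C\cup Z')$ is empty or
has smaller dimension than $Z$, so there is
$y\in Z\setminus\bigcup_{n\ge 0}f^n(A)$. Consider points
$y=y_0,y_1,\ldots,y_n$ with $f(y_{i+1})=y_i$. Those lying in $E$ form
an initial segment $y_0,\ldots,y_j$. They are not in $Z'$, because
$f(Z')=Z'$. So they are in $Z$, and hence not in $C$. Therefore
$\deg_{y_n}f^n\le d^k\nu_0$, which contradicts $y\in E$.
\end{proof}

\subsection{Contraction towards the post-critical set}

Suppose that $E\ne\emptyset$. Choose homogeneous polynomials $P_j$ of
the same degree $e$ generating the ideal sheaf of the reduced set $D$
in $V$, and put
\[u([v])=\max_j|P_j(v)|/\|v\|^e.\]
This is a Lipschitz function on $V$ with zero set $D$.

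\begin{lemma}
\label{l:local} For every $x\in E$ there is $n\ge 1$ such that
$u\circ f^n\le u/2$ on a neighborhood of $x$.
\end{lemma}

\begin{proof}
Fix an integer $M\ge 1$, to be chosen later. Let us first find
$n\ge 1$ and a germ $\varphi$ at $y=f^n(x)$ such that
\begin{equation}
\label{eq:phi}
\varphi\in\m_y\setminus\m_y^2,\qquad\varphi\circ f^n\in\m_x^M.
\end{equation}
The images of $\{\psi\circ f^n:\psi\in\m_{f^n(x)}\}$ in the
finite-dimensional space $\m_x/\m_x^M$ form a decreasing sequence of
subspaces, which stabilizes. By Proposition~\ref{pr:E}, we can take
$n\ge 1$ in the stable range with $y=f^n(x)\in C$. Then $f$ is not an
embedding near $y$, so the map $f^*:\m_{f(y)}\arr\m_y/\m_y^2$ is not
onto. Take $\psi\in\m_y$ whose class is not in its image. By
stability, there is $\chi\in\m_{f(y)}$ with
$\psi\circ f^n-\chi\circ f^{n+1}\in\m_x^M$. The germ
$\varphi=\psi-\chi\circ f$ satisfies~\eqref{eq:phi}.

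Let $l$ be as in Lemma~\ref{l:chevalley}. We claim that, in an affine
chart,
\begin{equation}
\label{eq:order}
u(f^n(z))=O\bigl(\|z-x\|^{M/l-1}\bigr)\quad\text{as $z\to x$.}
\end{equation}
It is enough to check this along every sequence $z_i\to x$ such that
$f^n(z_i)\notin D$ and the points $a_i=\sigma^{-1}(f^n(z_i))$ converge
to some $a\in\sigma^{-1}(y)$. Take local coordinates at $a$. Since
$u\circ\sigma$ is Lipschitz, there is $c>0$ such that the ball $B_i$
with center $a_i$ and radius $r_i=c\cdot u(f^n(z_i))$ is disjoint from
$\sigma^{-1}(D)$. Note that $r_i\to 0$, as $y\in D$.

Since $f^n$ is a covering over $V^\circ$, there are holomorphic maps
$h_i:B_i\arr V$ with $f^n\circ h_i=\sigma$ and $h_i(a_i)=z_i$. The
sets $h_i(B_i)$ are connected and their images under the finite map
$f^n$ shrink to $y$. So they shrink to $x$. Put $\delta_i=\|z_i-x\|$.
By the Schwarz lemma, for large $i$ we have $\|h_i-x\|\le 2\delta_i$
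on the ball of radius $r_i\delta_i$ around $a_i$. On this ball
\[|\varphi\circ\sigma|=|\varphi\circ f^n\circ h_i|=O(\delta_i^M).\]
Some partial derivative of $\varphi\circ\sigma$ of order at most $l$
does not vanish at $a$. Cauchy's estimate for this derivative at $a_i$
gives $(r_i\delta_i)^l=O(\delta_i^M)$, which proves~\eqref{eq:order}.

We now choose $M$. Let $\tau:V'\arr V$ be a resolution on which the
ideals of $D$ and of the point $x$ both become locally principal. Let
$b$ be the largest order of vanishing of the first ideal along a
component of the divisor $\tau^{-1}(x)$. Take $M$ with $M/l-1>b$.
Since $f^n(D)\subset D$, the dehomogenized functions $P_j\circ f^n$
belong to the ideal of $D$ at $x$. So, if $s$ is a local generator of
the ideal of $D$ on $V'$, then $(P_j\circ f^n\circ\tau)/s$ is
holomorphic. It vanishes on $\tau^{-1}(x)$, by~\eqref{eq:order}. As
$|s|$ is comparable to $u\circ\tau$ and $\tau$ is proper, we get
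$u(f^n(z))=o(u(z))$ as $z\to x$.
\end{proof}

\subsection{The basin}

Denote by $K$ the set of points whose orbits do not converge to $E$.
(If $E=\emptyset$, then $K=V$.) We call a compact set
$Q\subset V\setminus E$ \emph{admissible} if $f^{-1}(Q)\subset Q$ and
$\bigcap_nf^{-n}(Q)=K$.

\begin{proposition}
\label{pr:attracting} The set $E$ is attracting. Every compact subset
of $V\setminus E$ is contained in an admissible set. The set $K$ is
compact and contains $J$.
\end{proposition}

\begin{proof}
We may assume that $E\ne\emptyset$. By Lemma~\ref{l:local}, there are
an open set $O\supset E$ and a number $n_0$ such that every $z\in O$
satisfies $u(f^n(z))\le u(z)/2$ for some $1\le n\le n_0$. Let
$(z_n)_{n\ge 0}$ be a backward orbit, i.e., $f(z_{n+1})=z_n$. If it is
contained in $O$, then
\[\min_{i<n_0}u(z_i)\le 2^{-\lfloor n/n_0\rfloor}\max u\]
for every $n$. Hence some $z_i$ lies in $D$, and so $z_0\in D$.

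Let $R\subset O$ be any compact neighborhood of $E$. We claim that
every backward orbit $(z_n)$ contained in $R$ starts in $E$.
Otherwise only finitely many $z_n$ are critical, and after dropping
the first terms we may assume that none is. Let $W$ be a good
neighborhood of $z_0$. By Lemma~\ref{l:components}, the component of
$f^{-n}(W)$ containing $z_n$ is mapped biholomorphically onto $W$. The
inverse maps $h_n$ satisfy $f\circ h_{n+1}=h_n$, and are
equicontinuous by Lemma~\ref{l:ueda}. So for all $z$ close to $z_0$
the backward orbit $(h_n(z))$ lies in $O$. Then $D$ contains a
neighborhood of $z_0$, which is impossible.

The rest is a standard argument, compare~\cite{conley}. The compact
sets
\[R_n=\{f^n(z)\;:\;z,f(z),\ldots,f^n(z)\in R\}\]
decrease, and their intersection is $E$, by the claim. Choose $n$ such
that $f(R_n)$ lies in the interior of $R$. Let $U$ be the set of
points $z$ such that $z,\ldots,f^n(z)$ lie in the interior of $R$.
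Then $U$ is an open neighborhood of $E$, $f(U)\subset U$, and
$f^j(U)\subset R_j$ for all $j$. Therefore $E$ is attracting, $K$ is
compact, and $V\setminus U$ is admissible. The second statement
follows, as $R$ can be arbitrarily small.

By the Poincar\'e recurrence theorem, $\mu$-almost every point of the
basin of $E$ lies in $E$. Since $\mu(E)=0$ and the basin is open, it
is disjoint from $J$.
\end{proof}

\section{The expanding metric}
\label{s:metric}

\subsection{Uniformization}

Let $\pi:\X^\circ\arr V^\circ$ be the Galois covering with the deck
group $\G$. If $W$ is a good neighborhood of $y\notin E$, then each
component of $\pi^{-1}(W\setminus D)$ is a Galois covering of
$W\setminus D$ of finite degree $\nu(y)$. By the Grauert--Remmert
theorem~\cite[Expos\'e~XII, Th\'eor\`eme~5.4]{sga1}, it extends
uniquely to a finite branched covering of $W$ by a normal complex
space. Pasting these extensions together, we get a connected normal
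complex space $\X\supset\X^\circ$ with a proper holomorphic action of
$\G$ and the quotient map
\[\pi:\X\arr V\setminus E.\]
This is the orbispace structure on $V\setminus E$. An \emph{orbispace
length metric} is a $\G$-invariant length metric on $\X$ inducing its
topology.

\begin{defi}
A \emph{branch of level $n$} is a holomorphic map $h:\X\arr\X$ such
that $f^n\circ\pi\circ h=\pi$. The set of such branches is denoted
$\B_n$.
\end{defi}

\begin{lemma}
\label{l:branches} If $\xi,\eta\in\X$ and $f^n(\pi(\eta))=\pi(\xi)$,
then there is $h\in\B_n$ with $h(\xi)=\eta$. It is unique if
$\xi\in\X^\circ$. The set $\B_0$ is the deck group, and it acts on
$\B_n$ by post-composition with $d^{kn}$ orbits. We have
$\B_{n+m}=\B_m\circ\B_n$.
\end{lemma}

\begin{proof}
Suppose first that $\xi\in\X^\circ$. A loop in $V^\circ$ lifts to
loops in $\X^\circ$ if and only if all its lifts by the iterates of
$f$ are loops. This property passes to the lifts of the loop by $f^n$.
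Applying the lifting criterion to the covering $f^n$ and then to the
covering $\pi$, we get a unique continuous map
$h:\X^\circ\arr\X^\circ$ with $f^n\circ\pi\circ h=\pi$ and
$h(\xi)=\eta$. It is holomorphic.

Let $\Omega$ be a small connected neighborhood of a point
$\zeta\in\X$. The set $\Omega\cap\X^\circ$ is connected, so
$\pi\circ h$ maps it to a small neighborhood $W'$ of one point of
$f^{-n}(\pi(\zeta))$. This point is not in $E$, and
$h(\Omega\cap\X^\circ)$ lies in one component of $\pi^{-1}(W')$. So
$h$ is bounded in a local embedding, and extends to $\Omega$ by
normality. Thus $h\in\B_n$. The statements about $\B_0$, the orbits,
and the composition follow by evaluating branches at one point of
$\X^\circ$.

Let now $\xi$ be arbitrary. Since $\pi$ and $f$ are open, there are
$\xi_i\to\xi$ and $\eta_i\to\eta$ with $\xi_i\in\X^\circ$ and
$f^n(\pi(\eta_i))=\pi(\xi_i)$. Let $h_i\in\B_n$ map $\xi_i$ to
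$\eta_i$. As $\B_n$ has finitely many orbits and the action is proper,
the sequence $h_i$ has a constant subsequence. Its value maps $\xi$ to
$\eta$.
\end{proof}

\subsection{Compactness}

Choose a $\G$-invariant Hermitian metric $|\cdot|$ on the Zariski
tangent spaces of $\X$. It is obtained by averaging the Euclidean
metrics of local embeddings over the finite stabilizers, and using a
partition of unity on $V\setminus E$. We add to it
$|d(\theta\circ\pi)|^2$ and the square of the conjugate differential,
where $\theta$ is a smooth exhaustion function of $\PC^N\setminus E$.

Let $\rho$ be the associated length metric. It induces the topology of
$\X$: locally it dominates a multiple of the Euclidean distance, and
short curves from a point to nearby points are provided by a
resolution of singularities. Bounded sets project to relatively
compact subsets of $V\setminus E$, over which the action is
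co-compact. So $\rho$ is complete, and its closed balls are compact by
the Hopf--Rinow theorem. Diameters in $\X$ are measured in $\rho$.

If $W$ is a small connected neighborhood of a point of $V\setminus E$,
then the components of $\pi^{-1}(W)$ are isometric to each other and
have small diameter. Lebesgue's lemma gives the following property.
\begin{itemize}
\item[$(*)$] For every compact $Q\subset V\setminus E$ and
$\epsilon>0$ there is $\delta>0$ such that, for every ball $B$ of
radius $\delta$ centered in $Q$, all components of $\pi^{-1}(B)$ have
diameter less than $\epsilon$.
\end{itemize}

\begin{lemma}
\label{l:compact} The family of all branches is equicontinuous. For
compact sets $A,A'\subset\X$, the branches $h$ with
$h(A)\cap A'\ne\emptyset$ form a relatively compact subset of the
space of holomorphic self-maps of $\X$.
\end{lemma}

\begin{proof}
Let $\xi\in\X$, and let $Q$ be an admissible set containing
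$\pi(\xi)$. Then $\pi(h(\xi))\in Q$ for all branches $h$, and the maps
$\pi\circ h$ are equicontinuous by Lemma~\ref{l:ueda}. Applying $(*)$
to the images of a small connected neighborhood of $\xi$, we get
equicontinuity at $\xi$. Since $\X$ is connected, the images of a
compact set under all branches have bounded diameters. The second
statement follows from the Arzel\`a--Ascoli theorem.
\end{proof}

\subsection{Shrinking of the branches}

\begin{lemma}
\label{l:fixed} Let $a:\X\arr\X$ be a limit of branches whose levels
tend to infinity. Then the set of fixed points of $a$ is discrete.
\end{lemma}

\begin{proof}
The fixed set is a closed analytic subset of $\X$. Suppose that it has
an irreducible component $Y$ of positive dimension. By
Proposition~\ref{pr:attracting}, we have $\pi(a(\X))\subset K$, hence
$\pi(Y)\subset K$. By Lemma~\ref{l:ueda}, the map $\pi\circ a$ has
local holomorphic lifts $\Phi$ with $G\circ\Phi=0$. On $Y$ they
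satisfy
\[[\Phi]=\pi,\qquad\|\Phi\|=e^{-g\circ\pi}.\]

Let $\delta\in(0,1)$ be given by $(*)$ for $Q=K$ and $\epsilon=1$.
Take any $\eta\in Y$. Let $B$ be the open ball of radius $\delta$
around $\pi(\eta)$, and let $\Omega$ be the component of $\pi^{-1}(B)$
containing $\eta$. It is relatively compact, and $\pi(\partial\Omega)$
lies on the sphere of radius $\delta$. Consider the continuous
function
\[\psi(\zeta)=e^{-g(\pi(\zeta))}\cos\dist(\pi(\zeta),\pi(\eta)),
\qquad\zeta\in Y.\]
Locally $\psi=|\langle\Phi,w\rangle|$, where $w$ is a unit vector
representing $\pi(\eta)$. So $\psi$ is locally the modulus of a
holomorphic function. The analytic set $Y\cap\Omega$ has no compact
components, since $\pi$ maps it with discrete fibers into an affine
chart. By the maximum principle, there is
$\eta'\in Y\cap\partial\Omega$ with $\psi(\eta')\ge\psi(\eta)$, i.e.,
\[g(\pi(\eta'))\le g(\pi(\eta))+\log\cos\delta.\]
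The number $\log\cos\delta$ is negative and does not depend on $\eta$.
Repeating the step, we see that $g$ is not bounded from below. But $g$
is continuous on the compact space $V$.
\end{proof}

\begin{proposition}
\label{pr:shrinking} For every compact set $A\subset\X$ we have
$\sup_{h\in\B_n}\diam h(A)\to 0$ as $n\to\infty$.
\end{proposition}

\begin{proof}
Suppose that there are branches $h$ of arbitrarily high level with
$\diam h(A)\ge\epsilon>0$. Fix $\xi\in A$, an admissible set
$Q\ni\pi(\xi)$, and a compact set $A'\subset\X$ with
$\pi(A')\supset Q$. Call a branch $b$ \emph{normalized} if
$b(\xi)\in A'$. Every branch becomes normalized after post-composition
with a deck transformation. By Lemma~\ref{l:compact}, the closure
$\mathcal{F}$ of the set of normalized branches is compact. Fix a
metric on $\mathcal{F}$. By the same lemma, there is $\delta>0$ such
that all branches map sets of diameter less than $\delta$ meeting $A'$
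to sets of diameter less than $\epsilon$.

Let $h\in\B_n$ satisfy $\diam h(A)\ge\epsilon$. Write $h$ as a
composition of $n$ branches of level one, and normalize the partial
compositions. We get normalized branches $b_i\in\B_i$, $0\le i\le n$,
such that $b_j\in\B_{j-i}\circ b_i$ for $i<j$, and
$h\in\B_{n-i}\circ b_i$. In particular, $\diam b_i(A)\ge\delta$.

Given $m$, take $n$ so large that two of the maps
$b_0,b_m,b_{2m},\ldots$ are at distance less than $1/m$ in
$\mathcal{F}$. Write them as $c_m$ and $a_m\circ c_m$, where $a_m$ is
a branch of level at least $m$. Since $a_m$ maps a point of $A'$ to
$A'$, we may pass to a subsequence along which $a_m\to a$ and
$c_m\to c$. Then $a\circ c=c$ and $\diam c(A)\ge\delta$. So $a$ fixes
every point of the connected set $c(\X)$, which is not a singleton.
This contradicts Lemma~\ref{l:fixed}.
\end{proof}

\begin{proposition}
\label{pr:KJ} For all $y\in V\setminus E$ and $z\in K$ there are
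points $y_n\in f^{-n}(y)$ converging to $z$. Consequently, $K=J$.
\end{proposition}

\begin{proof}
Choose $\zeta\in\pi^{-1}(z)$, and a compact set $A$ containing a point
$\eta\in\pi^{-1}(y)$ and such that $\pi(A)\supset K$. Let $\xi_n\in A$
be a point over $f^n(z)$. By Lemma~\ref{l:branches}, there is
$h_n\in\B_n$ with $h_n(\xi_n)=\zeta$. Then $h_n(\eta)\to\zeta$ by
Proposition~\ref{pr:shrinking}, and we put $y_n=\pi(h_n(\eta))$.
Taking $y\in J$, we get $K\subset J$.
\end{proof}

\subsection{Sub-hyperbolicity}

\begin{theorem}
\label{th:metric} Let $Q$ be an admissible set, for instance an
admissible neighborhood of $J$. There are $\lambda<1$ and a complete
$\G$-invariant length metric on $\X$, given by a continuous norm
$|\cdot|_*$ on the tangent spaces, such that
\[|dh(v)|_*\le\lambda|v|_*\]
for all $h\in\B_1$ and all vectors $v$ tangent at points of
$\pi^{-1}(Q)$. In other words, lifting by $f$ multiplies the length of
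every orbispace path in $Q$ by at most $\lambda$.
\end{theorem}

\begin{proof}
Note that the branches map $\pi^{-1}(Q)$ to itself. Let us show that
the supremum of $\|d_\xi h\|$ over $h\in\B_n$ and $\xi\in\pi^{-1}(Q)$
tends to zero. Consider any sequence of such pairs $(h_i,\xi_i)$ with
levels tending to infinity. Composing with deck transformations on
both sides and passing to a subsequence, we may assume that
$\xi_i\to\xi$ and $h_i(\xi_i)\to\eta$. By
Proposition~\ref{pr:shrinking}, the maps $h_i$ converge to the
constant $\eta$.

Embed neighborhoods of $\xi$ and $\eta$ as closed analytic subsets of
balls, sending $\eta$ to the origin. Restriction of holomorphic
functions from a ball to a closed analytic subset is a continuous
surjection of Fr\'echet spaces, hence is open. So the maps $h_i$ have
extensions to the ball that converge locally uniformly to zero.
Therefore $\|d_{\xi_i}h_i\|\to 0$.

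Put $|v|_n=\max_{h\in\B_n}|dh(v)|$. It is a continuous $\G$-invariant
seminorm, since $\B_n$ has finitely many orbits and
$\B_n\circ\B_0=\B_n$. We have $|v|_0=|v|$, and $|dh(v)|_n\le|v|_{n+1}$
for $h\in\B_1$. Choose $m$ such that $|v|_m\le|v|/2$ over $Q$, and
define
\[\lambda=2^{-1/m},\qquad|v|_*=\sum_{n=0}^{m-1}\lambda^{-n}|v|_n.\]
This norm dominates $|\cdot|$ and is locally comparable to it. So it
defines a complete length metric inducing the topology of $\X$. Over
$Q$ we have $\lambda^{-m}|v|_m\le|v|_0$, hence
\[|dh(v)|_*\le\lambda\sum_{n=1}^{m}\lambda^{-n}|v|_n\le\lambda|v|_*\]
for all $h\in\B_1$.
\end{proof}

The points of a compact set $A\subset\X$ can be connected by curves of
bounded length lying over one admissible set. It follows that there
are $c_A>0$ and $\lambda_A<1$ such that
\begin{equation}
\label{eq:exp}
\diam h(A)\le c_A\lambda_A^n\quad\text{for all $h\in\B_n$.}
\end{equation}

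\section{Polyhedral models of the Julia set}
\label{s:model}

\subsection{The limit space}

Fix $\xi_0\in\pi^{-1}(t)$. By Lemma~\ref{l:branches}, a path in
$V^\circ$ from $t$ to a point of $f^{-n}(t)$ determines a unique branch
of level $n$ mapping $\xi_0$ to the end of the lift of the path that
starts at $\xi_0$. We write the branch determined by a loop $\gamma$
as $\xi\mapsto\xi\cdot\gamma$, and the one determined by $\ell_x$ as
$\xi\mapsto\xi\otimes x$. The first rule is a right action of $\G$.
Put $\xi\otimes xv=(\xi\otimes x)\otimes v$ for words $v$.

The paths $\gamma_x\ell_x$ and $\ell_{\gamma(x)}\gamma|_x$ are
homotopic. Their lifts end at $(\xi_0\cdot\gamma)\otimes x$ and at
$(\xi_0\otimes\gamma(x))\cdot\gamma|_x$, respectively. By uniqueness
and induction,
\begin{equation}
\label{eq:recursion}
(\xi\cdot\gamma)\otimes v=(\xi\otimes\gamma(v))\cdot\gamma|_v
\end{equation}
for all $\xi$, $\gamma$, and $v$. It follows that every element of
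$\B_n$ has the form $\xi\mapsto(\xi\otimes v)\cdot\gamma$ with
$v\in\alb^n$. So for $\xi\in\X^\circ$ the points $\pi(\xi\otimes v)$,
$v\in\alb^n$, exhaust $f^{-n}(\pi(\xi))$, and hence are pairwise
different.

\begin{lemma}
\label{l:identify} If $v,w\in\alb^n$ and
$\pi(\xi\otimes v)=\pi(\eta\otimes w)$, then there is $\gamma\in\G$
such that $\eta=\xi\cdot\gamma$ and $\gamma(w)=v$.
\end{lemma}

\begin{proof}
Applying $f^n$, we get $\eta=\xi\cdot\gamma$ for some $\gamma$. Then
$\pi(\xi\otimes v)=\pi(\xi\otimes\gamma(w))$ by~\eqref{eq:recursion}.
If $\xi\in\X^\circ$, this implies $\gamma(w)=v$.

In general, the maps $\pi(\,\cdot\otimes v)$ and
$\pi(\,\cdot\otimes w)$ are open, since they are holomorphic maps with
discrete fibers between normal spaces of the same dimension. So there
are $\xi_i\to\xi$ and $\eta_i\to\eta$ with $\xi_i\in\X^\circ$ and
$\pi(\xi_i\otimes v)=\pi(\eta_i\otimes w)$. The corresponding elements
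$\gamma_i$ have a constant subsequence, because the action is proper.
\end{proof}

The proof of the next theorem follows the scheme used for expanding
coverings in~\cite[Chapter~5]{nek:book}.

\begin{theorem}
\label{th:limit} The group $\G=\img{f}$ is contracting. The map
\[\phi(\ldots x_2x_1)=\lim_{n\to\infty}\pi(\xi_0\otimes x_n\ldots x_1)\]
induces a homeomorphism $\lims\arr J$ conjugating $\si$ with $f$.
\end{theorem}

\begin{proof}
Apply~\eqref{eq:exp} to the finite set consisting of $\xi_0$ and the
points $\xi_0\otimes x$, $x\in\alb$. We see that
$\xi_0\otimes x_n\ldots x_1$ converges uniformly to a continuous map
$\Theta:\xmo\arr\X$, and that the set of all points $\xi_0\otimes v$
is bounded. Let $T$ be the closed $1$-neighborhood of this set. It is
compact and contains the image of $\Theta$. The set
\[\nuke=\{\gamma\in\G\;:\;T\cdot\gamma\cap T\ne\emptyset\}\]
is finite. For a fixed $\gamma$ and all long words $v$, the point
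$(\xi_0\cdot\gamma)\otimes v$ is within distance $1$ of
$\xi_0\otimes v$. Then $\gamma|_v\in\nuke$ by~\eqref{eq:recursion}, so
$\G$ is contracting.

The map $\phi=\pi\circ\Theta$ is continuous. Its image is contained in
$K=J$ by Proposition~\ref{pr:attracting}. It is equal to $J$ by
Proposition~\ref{pr:KJ} for $y=t$ and by uniform convergence. Since
$f(\pi(\xi\otimes x))=\pi(\xi)$, the map $\phi$ semiconjugates the
shift with $f$.

Consider sequences $\mathbf{x}=\ldots x_2x_1$ and
$\mathbf{y}=\ldots y_2y_1$, and let $v_n=x_n\ldots x_1$,
$w_n=y_n\ldots y_1$. We have $\Theta(\mathbf{x})=\xi_n\otimes v_n$ and
$\Theta(\mathbf{y})=\eta_n\otimes w_n$, where $\xi_n,\eta_n\in T$ are
the values of $\Theta$ on the shifted sequences. If
$\phi(\mathbf{x})=\phi(\mathbf{y})$, then Lemma~\ref{l:identify} gives
$\gamma_n\in\nuke$ with $\gamma_n(w_n)=v_n$. So the sequences are
asymptotically equivalent.

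Conversely, let $\gamma_n(w_n)=v_n$, where the $\gamma_n$ belong to a
finite set. Then
$\pi(\xi_0\otimes v_n)=\pi((\xi_0\cdot\gamma_n)\otimes w_n)$
by~\eqref{eq:recursion}, and
$(\xi_0\cdot\gamma_n)\otimes w_n\to\Theta(\mathbf{y})$
by~\eqref{eq:exp}. Hence $\phi(\mathbf{x})=\phi(\mathbf{y})$. Thus
$\phi$ induces a continuous bijection of the compact space $\lims$
onto $J$, which is a homeomorphism.
\end{proof}

This completes the proof of Theorem~\ref{th:main}.

\subsection{Complexes approximating the Julia set}

Theorems~\ref{th:models} and~\ref{th:limit} give the following.

\begin{corollary}
\label{cor:models} The Julia set $J$ of every post-critically finite
endomorphism $f$ is connected and locally connected. For some $m\ge 1$
the dynamical system $(J,f^m)$ is topologically conjugate to the
inverse limit of the finite complexes
$\M_n=\Xi\otimes\bim^{\otimes mn}/\img{f}$ with the map induced by the
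maps $p_n$.
\end{corollary}

\begin{corollary}
The map $f_0$ uniformly expands, near its Julia set, an orbispace
metric on $\PC^2\setminus\{[1:0:0]\}$, as conjectured
in~\cite{nek:julia}. The dynamical system $(\M_\infty,p_\infty)$
of~\cite[Theorem~5.7]{nek:julia} is topologically conjugate to the
restriction of $f_0$ to the complement of its Fatou set.
\end{corollary}

\begin{proof}
The point $[1:0:0]$ is fixed and critical, so it belongs to $E$. None
of the critical lines $w=2z$, $w=2u$, $w=0$ is periodic: the first
lands on the cycle $\{z=u\}\leftrightarrow\{z=w\}$, and the other two
land on the invariant line $w=u$. By the proof of
Proposition~\ref{pr:E}, the set $E$ contains no curves. So it is a
finite union of attracting cycles.

The open map $[z:w:u]\mapsto[w:u]$ would send any attracting cycle
other than $[1:0:0]$ to an attracting cycle of the Latt\`es map
$(1-2/w)^2$, which has none. Hence $E=\{[1:0:0]\}$, and $J$ is the
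complement of the Fatou set. By~\cite[Theorem~5.7]{nek:julia}, the
system $(\M_\infty,p_\infty)$ is conjugate to the limit dynamical
system of $\img{f_0}$. It remains to apply Theorem~\ref{th:main}.
\end{proof}

\section{Dynamics on the attractor}

\subsection{Invariant subvarieties}

The following fact is known, see~\cite[Lemma~2.3.2]{sunzhao}
and~\cite{le}. We include a short proof.

\begin{lemma}
\label{l:inherit} Let $Y\subset V$ be an irreducible subvariety of
positive dimension with $f(Y)=Y$. Then the lift $\wh f$ of $f$ to the
normalization of $Y$ is post-critically finite.
\end{lemma}

\begin{proof}
The lift is polarized by the pull-back of $L$. Take a stratification
in which $D$ and $Y$ are unions of strata, and let $S$ be the stratum
that is open in $Y$. Let $W$ be a neighborhood of a point of $S$ as in
Subsection~\ref{ss:good}, with $W\cap Y=W\cap S$. Let $W'$ be a
component of $f^{-n}(W)$. By Lemma~\ref{l:components}, the finite map
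$f^n:W'\cap f^{-n}(S)\arr W\cap S$ is bijective. So it is
biholomorphic, as $W\cap S$ is a manifold. The set $Y\cap W'$ is an
analytic subset of full dimension of the connected manifold
$W'\cap f^{-n}(S)$, hence is empty or equal to it.

Thus all iterates of $\wh f$ are unramified over $S$. The singular
points of the normalization, together with the critical values of all
the iterates, form a forward invariant set disjoint from the preimage
of $S$. Its Zariski closure can be taken as $D$.
\end{proof}

So Theorem~\ref{th:main} applies to the first return map on the
normalization of every periodic irreducible subvariety $Y$. Denote by
$J(Y)$ and $E(Y)$ the images in $Y$ of its Julia set and of its
attractor. They do not change if $f$ is replaced by an iterate. If $Y$
is a point, put $J(Y)=Y$ and $E(Y)=\emptyset$. The set $J(Y)$ is a
finite-to-one image of the limit space of a contracting group.
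Periodic points are dense in it, since they are dense in $\xmo$.

\subsection{The non-wandering set}

Let $V=\PC^k$. In this subsection only, we use the following part of
\cite[Theorem~B]{sunzhao}. For every periodic point $p$ there are an
irreducible subvariety $Y_p$, containing $p$ and smooth at $p$, and an
iterate $f^m$ fixing $p$ and $Y_p$, such that $f^m$ is an automorphism
of the germ $(Y_p,p)$ and $(f^m)^*\mathcal{I}\subset\mathcal{I}^2$ for
the ideal sheaf $\mathcal{I}$ of $Y_p$. The last property implies that
$Y_p$ is attracting for $f^m$. For $k=2$ compare the next theorem
with~\cite[Theorem~1.4]{ji}.

\begin{theorem}
\label{th:spectral} Let $f$ be a post-critically finite endomorphism
of $\PC^k$. After replacing $f$ by an iterate, there are finitely many
invariant irreducible subvarieties $Y_1=\PC^k,Y_2,\ldots,Y_s$ such
that the sets $J(Y_i)$ are pairwise disjoint and every orbit converges
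to one of them. Their union is the non-wandering set, and is the
closure of the set of periodic points.
\end{theorem}

\begin{proof}
Let $\Y$ be the smallest family that contains $\PC^k$ and, with each
$Z$, contains the irreducible components of $E(Z)$. It is a finite
family of periodic subvarieties, and we may assume that they are all
invariant. Call a periodic irreducible subvariety a \emph{core} if it
is attracting for an iterate of $f$. The space $\PC^k$ is a core.

Let $Z$ be periodic and irreducible, and let $Y$ be a core. Then
\begin{equation}
\label{eq:core}
J(Z)\cap Y\ne\emptyset\quad\Longrightarrow\quad Z\subset Y.
\end{equation}
Indeed, the basin of $Y$ has positive mass for the equilibrium measure
of $Z$. By Poincar\'e recurrence so does $Y\cap Z$, which therefore is
not a proper subvariety of $Z$. In particular, the sets $J(Y)$ of
different cores are disjoint.

Every core $Y$ belongs to $\Y$. To see this, take a minimal $Z\in\Y$
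containing $Y$. If $Y\ne Z$, then $Y\cap J(Z)=\emptyset$
by~\eqref{eq:core}. By Theorem~\ref{th:main}, the iterates converge to
$E(Z)$ uniformly on $Y$. Since $Y$ is periodic, $Y\subset E(Z)$, which
contradicts minimality. Let $Y_1,\ldots,Y_s$ be the cores.

We claim that, for a core $Y$, every $z\in Y\setminus J(Y)$ lies in
the basin of a core of smaller dimension. The orbit of $z$ converges
to $E(Y)$. Applying Theorem~\ref{th:main} repeatedly to points of the
$\omega$-limit set of $z$, we see that this set meets $J(Z)$ for some
$Z\in\Y$ with $Z\subset E(Y)$. Take a periodic point $p\in J(Z)$. The
variety $Y_p$ is a core, so $Z\subset Y_p$ by~\eqref{eq:core}, and $z$
is in the basin of $Y_p$. The point $p$ is a smooth non-critical fixed
point of $f^m|_{Y_p}$. So $p\notin E(Y_p)$ by Proposition~\ref{pr:E},
and hence $p\in J(Y_p)$. Then $Y_p\subset Y$ by~\eqref{eq:core}, and
$Y_p\ne Y$ because $p\in E(Y)$. This proves the claim.

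Given $z\in\PC^k$, choose a core $Y$ of the smallest dimension whose
basin contains $z$. Basins are open, so by the claim the
$\omega$-limit set of $z$ lies in $J(Y)$. If $z$ is non-wandering,
then $z\in Y$, since $Y$ is attracting. In this case $z\in J(Y)$, again
by the claim. Finally, periodic points are dense in each $J(Y_i)$.
\end{proof}

\end{document}
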